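# Arbitrarily Large Regular Graphs without Internal Partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stable states of majority processes, in which a node changes its color whenever most of its neighbors have the other color. A stable state that uses both colors is called an internal partition. The internal partition conjecture of DeVos and of Ban and Linial states that for every $d$, only finitely many $d$-regular graphs have no such partition.

We disprove this conjecture. For every sufficiently large $d$, odd or even, we construct infinitely many $d$-regular graphs whose only stable states are the two monochromatic ones. The construction passes the influence of small cliques through levels of geometrically increasing size. Papp and Wattenhofer used such levels under a random initial coloring, which keeps each level balanced. In our graphs, the required balance follows from stability itself.

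## 1 Introduction

Two-colorings of a graph are a basic model for networks in which everyone holds one of two opinions. In a *majority process*, the nodes act one at a time, and a node switches its color if more than half of its neighbors disagree with it. Every switch reduces the number of bichromatic edges, so the process ends in a *stable* coloring.

The two monochromatic colorings are always stable. Any other stable coloring splits the nodes into two nonempty classes such that every node has at least half of its neighbors in its own class. Such a split is called an *internal partition*, and also a friendly or satisfactory partition. Thus a graph has an internal partition exactly if disagreement can last forever in it.

Complete graphs have no internal partition, and neither does $K_{d,d}$ for odd $d$. In these examples, however, each node sees a large part of the graph. If the degree is fixed and the graph is huge, one expects enough room for two separate communities. This expectation is a well-known conjecture.

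**Conjecture** (DeVos [7]; Ban and Linial [2]). *For every $d$, all but finitely many $d$-regular graphs have an internal partition.*

The conjecture is true for $d=3,4$ [17] and $d=6$ [2]. To our knowledge, it was open for $d=5$ and for every $d\ge7$. We show that it fails for all large degrees:

- for every sufficiently large $d$, there are infinitely many $d$-regular graphs without an internal partition (Theorem 4);
- consequently, there are arbitrarily large graphs of a fixed degree on which the majority process ends in unanimity from every initial coloring and under every order of switches.

Our starting point is a lower bound of Papp and Wattenhofer [16] on stabilization time from a random coloring. It rests on the observation that a light set of nodes can control a heavier one, as long as the other neighbors of the heavier set are balanced between the colors. Repeating this over many levels, a small monochromatic set gains a very large influence.

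In our problem there is no randomness to provide the balance, and we must handle every coloring. In particular, a coloring may contain a slight bias that exactly cancels the influence of the lighter levels. Most of our construction serves to exclude such cancellations.

## 2 Related work

Internal partitions were studied algorithmically by Gerber and Kobler [9]. Bazgan, Tuza and Vanderpooten showed that deciding their existence is NP-complete in general graphs; see their survey [4].

Several results come very close to the conjecture. Stiebitz [18] proved that a graph of minimum degree at least $a+b+1$ splits into two parts of minimum degrees at least $a$ and $b$. In a regular graph, this misses an internal partition by at most one neighbor per node. The gap disappears for triangle-free graphs of even degree by a theorem of Kaneko [11], and for graphs without 4-cycles by a theorem of Ma and Yang [13]. Anastos, Cooley, Kang and Kwan [1] proved that the conjecture holds if a tiny fraction of the nodes may be exceptional. Our theorem shows that these results cannot be made exact for all large regular graphs.

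There are also positive results for special graphs. Linial and Louis [12] proved that almost all regular graphs of a fixed even degree have an internal partition. Bärnkopf, Nagy and Paulovics [3] studied the 5-regular case. Ferber, Kwan, Narayanan, Sah and Sawhney [8] found almost friendly bisections in dense random graphs. On the negative side, the counterexamples of a given degree that we know from the literature, including those in [2], have $O(d)$ nodes.

Constructions in which a few nodes decide the outcome of majority dynamics go back to Berger [5], who used synchronous updates and unbounded degrees. The closest construction to ours is that of [16], discussed in Section 3.3. Both concern the evolution from particular or random initial colorings, and neither restricts the set of all stable colorings. Our use of expansion to turn a clear majority into unanimity is standard; see Mossel, Neeman and Tamuz [15].

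## 3 Model definition and tools

### 3.1 Preliminaries

All graphs are finite, simple and undirected. A *coloring* assigns to every node $v$ a value $x_v=+1$ (white) or $x_v=-1$ (black). The node $v$ is *switchable* if $x_v\sum_{u\in N(v)}x_u<0$, and the coloring is *stable* if no node is switchable. If $x$ is stable, then so is $-x$.

We fix a sufficiently small constant $t>0$ such that $1/t$ is an integer, and set
$$\xi=t^7,\qquad \rho=t^8,\qquad \eta=\rho/2,\qquad \gamma=t^{15},\qquad \varepsilon=t^{30},\qquad \lambda=t^{31}.$$
The notation $O(\cdot)$ hides only absolute constants. The degree $d$ is sufficiently large in terms of $t$. We write it as
$$d=\Delta+k,\qquad \gamma\Delta\le k\le 2\gamma\Delta,$$
where $\Delta$ is a multiple of a constant that depends only on $t$ (see Appendix A). This is possible for every large $d$.

### 3.2 Templates

We describe most of our graph by a small weighted graph, the *template*. Its nodes are called *blocks*. Distinct blocks have a weight $\omega(A,A')=\omega(A',A)\ge0$, and we write $\omega(A)=\sum_{A'}\omega(A,A')$. Every block also has a *volume*, which is $\operatorname{vol}(A)=\omega(A)$ unless stated otherwise.

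Let $\pi,\pi'$ be probability distributions on disjoint sets of blocks. To *join $\pi$ and $\pi'$ with weight $c$* means to add $c\,\pi(A)\pi'(A')$ to $\omega(A,A')$ for all $A$ in the support of $\pi$ and $A'$ in the support of $\pi'$. We identify a block with the distribution concentrated on it.

In a *realization* of the template, each block $A$ is a set of $\operatorname{vol}(A)\Delta$ nodes. Any two blocks are connected by a biregular bipartite graph with $\omega(A,A')\Delta^2$ edges, called *template edges*. Thus every node of $A$ has an $\omega(A,A')/\omega(A)$ fraction of its template neighbors in $A'$. If $\operatorname{vol}(A)=\omega(A)$, it has exactly $\Delta$ template neighbors.

We also require these bipartite graphs to mix well. Whenever $\omega(A,A')>0$ and $f$ is a real function on $A'$, we require
$$\frac1{|A|}\sum_{v\in A}\big(f_{v,A'}-f_{A'}\big)^2\le\lambda^2\operatorname{Var}_{A'}(f).\tag{1}$$
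Here $f_{A'}$ is the average of $f$ over $A'$, and $f_{v,A'}$ is its average over the template neighbors of $v$ in $A'$.

For a coloring $x$, we write $x_A$ for the average color of $A$, and $x_\pi=\sum_A\pi(A)x_A$. The *pull* on a block is
$$h_A=\sum_{A'}\omega(A,A')\,x_{A'}.$$
We call a block *white* if $x_A\ge1-\varepsilon$, and *black* if $x_A\le-1+\varepsilon$. A block may be neither.

### 3.3 Application of earlier results

**Construction idea for growing influence.** In the Growing Phase of [16], the degrees double from each level to the next. A monochromatic level can still recolor the next one, since the level after that is randomly colored and hence balanced. The Simulation Phase of the same paper uses two oppositely colored sets whose influences cancel. Our ladders combine these two ideas: their levels grow geometrically, and each level consists of two blocks that are forced to take opposite colors. We use no theorem from [16].

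**Black box construction for expanders.** To obtain (1), we use the following result, which extends the 2-covers of Marcus, Spielman and Srivastava [14].

**Theorem** (from [10], applied to $K_{p,q}$). *For all $p,q\ge2$ and $r\ge1$, the graph $K_{p,q}$ has an $r$-fold cover whose new adjacency eigenvalues have absolute value at most $\sqrt{p-1}+\sqrt{q-1}$.*

In an $r$-fold cover, every node is replaced by a *fiber* of $r$ nodes, and every edge by a perfect matching between two fibers. The new eigenvalues are those that are not inherited from $K_{p,q}$.

## 4 Basic observations

### 4.1 Adjacent twins

The following fact is the reason why complete graphs have no internal partition.

**Lemma 1.** *In a stable coloring, two adjacent nodes with the same closed neighborhood have the same color.*

*Proof.* Suppose that $u$ is white and $v$ is black, and let $S$ be the sum of the colors of their common neighbors. Stability gives $S-1\ge0$ at $u$ and $S+1\le0$ at $v$, a contradiction. ∎

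### 4.2 Blocks follow their pull

For a function $f$ on the nodes of a realization, let $\bar f(v)$ be its average over all template neighbors of $v$.

**Lemma 2.** *For every block $A$,*
$$\frac1{|A|}\sum_{v\in A}\Big(\bar f(v)-\sum_{A'}\frac{\omega(A,A')}{\omega(A)}f_{A'}\Big)^2\le\lambda^2\max_{A'}\operatorname{Var}_{A'}(f).$$

*Proof.* The expression in parentheses is a convex combination of the differences in (1), and the square is convex. ∎

Call a node $v\in A$ *typical* if $|\bar x(v)-h_A/\omega(A)|\le\gamma/2$. By Lemma 2, the fraction of atypical nodes in any block is at most $4\lambda^2/\gamma^2\le\varepsilon/2$.

**Corollary 3.** *Suppose that every node of $A$ has $\Delta$ template neighbors and $k$ other neighbors. In a stable coloring, $A$ is white if $h_A\ge3\gamma\,\omega(A)$, and black if $h_A\le-3\gamma\,\omega(A)$.*

*Proof.* In the first case, the colors around a typical node sum to at least $\frac52\gamma\Delta-k>0$, so all typical nodes are white. The second case is symmetric. ∎

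## 5 Construction for large degrees

**Theorem 4.** *There is a constant $d_0$ such that for every $d\ge d_0$, there are infinitely many $d$-regular graphs in which every stable coloring is monochromatic.*

Such graphs are automatically connected. We build them from three kinds of parts.

- A *seed* is a clique of adjacent twins. By Lemma 1, it can never be split between the colors.
- A *ladder* carries the influence of a seed to two much larger sets. If these sets are not balanced against each other, the ladder pushes them towards their majority. If they are balanced, and one of them has a suitable bias from outside, then the ladder cannot be stable.
- A *module* combines two ladders. It takes a weak bias from a smaller, almost monochromatic module, and uses it to become almost monochromatic itself.

We stack $L$ modules, where $L$ is arbitrarily large. This section defines the graph, and Section 6 analyzes its stable colorings.

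### 5.1 Ladders

A ladder is attached to two distributions $Q_0,Q_0'$ on disjoint sets of existing blocks. It has a *strength* $s\ge1$ and a *margin* $g$, with $t^4\le g/s\le2t$. Let $c_j=s\rho^{j-1}$, and let $J\ge1$ be the largest index with $c_J\ge\frac12$. Then
$$\tfrac12\le c_J<\tfrac1{2\rho},\qquad \tfrac\rho2\le c_{J+1}<\tfrac12 .$$

The ladder has new blocks $Q_1,Q_1',\dots,Q_J,Q_J'$, $X$ and $Y$, with the following weights.

- For $1\le j\le J$, join $Q_{j-1}$ to $Q_j$ and $Q'_{j-1}$ to $Q'_j$ with weight $c_j(1+\eta)/2$ each. Join $Q_{j-1}$ to $Q'_j$ and $Q'_{j-1}$ to $Q_j$ with weight $c_j(1-\eta)/2$ each.
- Join $X$ to each of $Q_J$ and $Q'_J$ with weight $c_{J+1}$.
- Join $Y$ to $Q_0$ with weight $g(1-\xi)/2$, and to $Q'_0$ with weight $g(1+\xi)/2$.

Hence $\omega(Q_j)=\omega(Q_j')=c_j+c_{j+1}$ for $1\le j\le J$, while $\omega(X)=2c_{J+1}$ and $\omega(Y)=g$.

For $0\le j\le J$, *level $j$* consists of the *left* blocks, which form the support of $Q_j$, and the *right* blocks, which form the support of $Q_j'$. Level $J+1$ is the block $X$. Given a coloring, let
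$$M_j=\frac{x_{Q_j}+x_{Q'_j}}2,\qquad D_j=\frac{x_{Q_j}-x_{Q'_j}}2,\qquad M_{J+1}=x_X,\qquad D_{J+1}=0 .$$
Each $M_j\pm\eta D_j$ is a convex combination of the average colors on level $j$. For $1\le j\le J$, the pulls are
$$\begin{aligned}
h_{Q_j}/c_{j+1}&=(M_{j-1}+\eta D_{j-1})/\rho+(M_{j+1}+\eta D_{j+1}),\\
h_{Q'_j}/c_{j+1}&=(M_{j-1}-\eta D_{j-1})/\rho+(M_{j+1}-\eta D_{j+1}).
\end{aligned}\tag{2}$$
Furthermore,
$$h_X/\omega(X)=M_J,\qquad h_Y/\omega(Y)=M_0-\xi D_0.\tag{3}$$

We define the *force* of the ladder as
$$\varphi=sM_1+\tfrac g2\,x_Y .$$
The ladder contributes $Q_0(A)\,(\varphi+O(\xi s))$ to the pull on a left block $A$ of level 0, and $Q'_0(A)\,(\varphi+O(\xi s))$ to the pull on a right block. Up to a very small error, it therefore acts on both sides in the same way.

### 5.2 Modules

Let $V_i=\frac9{16}t^{-3i}$. Module 0 is a single block $B$, which we also call its *core*, and we set $\mu_0=B$. This is the only block with an exceptional volume: $\operatorname{vol}(B)=\frac34$.

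For $1\le i\le L$, the core of module $i$ consists of three blocks $P_i,P_i',R_i$. We use the distributions
$$\pi_i=\tfrac12P_i+\tfrac12P_i',\qquad \mu_i=\tfrac12\pi_i+\tfrac12R_i,\qquad \nu_i=(1-t^3)\mu_i+t^3P_i .$$
The module has two ladders:

| Ladder | Attached to $(Q_0,Q_0')$ | Strength | Margin |
|---|---|---|---|
| outer | $(\pi_i,\,R_i)$ | $tV_i$ | $2t^2V_i$ |
| inner | $(P_i,\,P_i')$ | $t^2V_i$ | $t^6V_i$ |

Finally, for $0\le i<L$, we join $\mu_i$ and $\nu_{i+1}$ with weight $V_i$. We use the convention $x_{\nu_{L+1}}=0$.

This completes the template. Note that $\omega(B)=\frac9{16}$, so every node of $B$ has $\frac34\Delta$ template neighbors. Every core block $A$ of a module $i\ge1$ satisfies $1\le tV_i/2\le\omega(A)\le2V_i$.

Let us record the pulls on the core of a module $i\ge1$. Write $V=V_i$, and let $\varphi$ and $\psi$ be the forces of the outer and the inner ladder. Put
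$$z=x_{\mu_{i-1}},\qquad E=\tfrac12V\big(x_{\nu_{i+1}}+(1-t^3)t^3z\big).$$
Since $V_{i-1}=t^3V$, we obtain
$$\begin{aligned}
h_{R_i}&=\varphi+E+O(t^8V),\\
h_{P_i'}&=\tfrac12(\varphi+E)+\psi+O(t^8V),\\
h_{P_i}&=\tfrac12(\varphi+E)+\psi+t^6Vz+O(t^8V).
\end{aligned}\tag{4}$$

### 5.3 Seeds and remaining edges

We take a realization of the template, which exists by Appendix A, and add the following.

**Ladder seeds.** In each ladder we have $\rho\Delta\le|X|<\Delta$ and $\Delta/2\le|Q_J|=|Q_J'|\le\Delta/\rho$. Choose a set $N\subseteq Q_J\cup Q_J'$ of $\Delta+1-|X|$ nodes, divided as evenly as possible between the two blocks. Add a clique of $k$ new nodes, and connect each of them to all of $X\cup N$. These new nodes have degree $(k-1)+(\Delta+1)=d$, and the nodes of $X\cup N$ now also have degree $d$.

**The base seed.** Add a clique of $\Delta/4+k$ new nodes. Connect each of them to all $\frac34\Delta$ nodes of $B$, and to one more new node, which we call a *spare* node. The nodes of this clique and of $B$ now have degree $d$.

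**Completion.** If the total number of nodes is odd, add a second spare node. Then add edges between nodes of degree less than $d$ until the graph is $d$-regular. Appendix B shows that this is possible for large $L$. The choice of these edges plays no role in the analysis.

Call the resulting graph $G_L$. Every seed is a clique of adjacent twins. Every node of a block other than $B$ has $\Delta$ template neighbors and $k$ other neighbors, so Corollary 3 applies to all these blocks.

## 6 Stable colorings of the construction

Throughout this section, we fix a stable coloring $x$ of $G_L$.

### 6.1 Analysis of a ladder

Consider any ladder. We define the *scaled pull* on a block $A$ of level $1\le j\le J$ as $F_A=h_A/c_{j+1}$, which is the quantity in (2). On level 0, we set $F_A=h_A/(sQ_0(A))$ for left blocks, and $F_A=h_A/(sQ'_0(A))$ for right blocks.

For $j\ge1$ we have $\omega(A)\le2c_{j+1}/\rho$. On level 0 we have $\omega(A)\le2s/t^2$, and the probability in the denominator is at least $\frac12$. In both cases, Corollary 3 gives
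$$F_A\ge t^6\ \Rightarrow\ A\text{ is white},\qquad F_A\le-t^6\ \Rightarrow\ A\text{ is black}.\tag{5}$$

We first show that the ladder reacts to even a small imbalance.

**Lemma 5.** *If $\sigma M_0\ge2\rho$ for some $\sigma\in\{\pm1\}$, then $\varphi=\sigma s+O(ts)$.*

*Proof.* Say $\sigma=+1$. By (2), both blocks of level 1 have scaled pull at least $(2\rho-\eta)/\rho-1=\frac12$, so they are white. Hence $M_1\ge1-\varepsilon$, and the claim follows from $g\le2ts$. ∎

The balanced case is the heart of the argument. We consider levels whose two sides lean towards opposite colors, but weakly enough that the next, lighter level could overturn them.

**Definition 6.** *A level $j\in\{0,\dots,J\}$ is* poised *if $|M_j|\le\frac23$ and*

- *$F_A-M_{j+1}\in[t^5,\frac35]$ for each of its left blocks $A$;*
- *$M_{j+1}-F_A\in[t^5,\frac35]$ for each of its right blocks $A$.*

**Lemma 7.** *No level is poised.*

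*Proof.* Suppose that level $j$ is poised. The definition, the equations (2) and the properties of the seed used below are preserved if we exchange the two colors and the two sides at the same time. We refer to this as symmetry. We begin with two observations.

(a) *We have $|M_{j+1}|\le\frac23$.* If $M_{j+1}>\frac23$, then every block of level $j$ has scaled pull at least $\frac1{15}$. All of them are then white, which contradicts $|M_j|\le\frac23$. The other sign is symmetric.

(b) *If some left block of level $j$ is not white, then $M_{j+1}<-t^5/2$, and all right blocks of level $j$ are black.* Indeed, that left block has $F_A<t^6$ by (5), so $M_{j+1}<t^6-t^5$. Every right block then has scaled pull below $-t^5$.

*Case $j<J$.* We show that level $j+1$ is also poised.

Assume first that some left block of level $j$ is not white. By (b), we have $M_{j+1}<-t^5/2$ and $M_j\le\varepsilon$. All blocks of level $j+2$ are then black. If $j+2\le J$, this holds because their scaled pulls are at most $(-t^5/2+\eta)/\rho+1<-1$. If $j+2=J+1$, it follows from (3) and Corollary 3.

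By (2), both blocks of level $j+1$ now have scaled pull at most
$$(\varepsilon+\eta)/\rho-1+\varepsilon<-\tfrac14 .$$
So they are both black, which contradicts (a).

Hence all left blocks of level $j$ are white, and by symmetry all right blocks are black. This gives $|M_j|\le\varepsilon$ and $D_j\ge1-\varepsilon$. Substituting into (2), we get
$$F_{Q_{j+1}}=M_{j+2}+\tfrac12+O(\rho),\qquad F_{Q'_{j+1}}=M_{j+2}-\tfrac12+O(\rho).$$
Together with (a), this shows that level $j+1$ is poised. It thus remains to rule out the last level.

*Case $j=J$.* The seed of the ladder is monochromatic by Lemma 1. By symmetry, we may assume that it is white.

By (a), the block $X$ is not white, so it contains a typical black node. The colors around this node sum to at least
$$\Delta(M_J-\gamma/2)+k\ \ge\ \Delta(M_J+\gamma/2).$$
Since the node is not switchable, $M_J\le-\gamma/2$. If $Q_J$ were white, we would have $M_J\ge-\varepsilon/2$, so $Q_J$ is not white. By (b), we conclude that $x_X<-t^5/2$ and that $Q_J'$ is black.

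Now consider the colors around a node of the seed.

- The other nodes of the seed contribute $k-1$.
- The block $X$ contributes at most $-|X|\,t^5/2\le-t^{13}\Delta/2$.
- The set $N$ is evenly divided, and $Q_J'$ has at most $\varepsilon|Q'_J|/2$ white nodes. So $N$ contributes at most $1+\varepsilon|Q_J'|\le1+t^{22}\Delta$.

The total is at most $(2t^{15}+t^{22}-t^{13}/2)\Delta<0$. This white node is therefore switchable, a contradiction. ∎

The block $Y$ lets us start this argument from a bias on only one side of level 0.

**Lemma 8.** *The following three conditions cannot hold together for any $\sigma\in\{\pm1\}$:*

1. *$|M_0|<2\rho$;*
2. *$|sF_A-\varphi-\sigma g|\le g/10$ for every left block $A$ of level 0;*
3. *$|sF_A-\varphi|\le g/10$ for every right block $A$ of level 0.*

*Proof.* Suppose that they hold. Replacing $x$ by $-x$ if necessary, we may assume $\sigma=+1$.

If $\varphi\ge-g/2$, then every left block has $F_A\ge\frac25g/s>t^6$ and is white. Otherwise, every right block has $F_A<-\frac25g/s$ and is black. In both cases, condition 1 gives $D_0\ge1-\varepsilon-2\rho\ge\frac12$.

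By (3), we get $h_Y/\omega(Y)\le2\rho-\xi/2<-3\gamma$, so $Y$ is black. Therefore $\varphi=sM_1-g/2+O(\varepsilon g)$.

It follows that $F_A-M_1$ for the left blocks, and $M_1-F_A$ for the right blocks, all lie between $\frac38g/s$ and $\frac58g/s$. Since $t^4\le g/s\le2t$, level 0 is poised. This contradicts Lemma 7. ∎

### 6.2 Analysis of a module

We now show that a module must choose a color unless the next larger module pulls on it strongly. The tolerance in the following lemma does not depend on $i$, which is what allows us to stack arbitrarily many modules.

**Lemma 9.** *Let $0\le i\le L$. If $|x_{\nu_{i+1}}|\le2t^3$, then the core blocks of module $i$ are all white or all black.*

*Proof.* We use induction on $i$.

For $i=0$, the base seed is monochromatic by Lemma 1. It gives every node of $B$ more than $\Delta/4$ neighbors of its color. The template neighbors of a typical node of $B$ contribute at most $\frac34\Delta(2t^3+\gamma/2)$ in absolute value. So all typical nodes of $B$ have the color of the seed.

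Let $i\ge1$, and use the notation of (4). The assumption gives $E=O(t^3V)$, and we always have $\psi=O(t^2V)$. Note that the quantity $M_0$ equals $x_{\mu_i}$ for the outer ladder and $x_{\pi_i}$ for the inner ladder. We distinguish three cases.

*Case 1: $|x_{\mu_i}|\ge2\rho$.* By Lemma 5, we have $\varphi=\sigma tV+O(t^2V)$ for some sign $\sigma$. All three pulls in (4) then have sign $\sigma$ and absolute value at least $tV/4$. By Corollary 3, the three core blocks have color $\sigma$, as claimed.

*Case 2: $|x_{\mu_i}|<2\rho$ and $|x_{\pi_i}|\ge2\rho$.* Lemma 5, applied to the inner ladder, gives $\psi=\sigma t^2V+O(t^3V)$ for some sign $\sigma$. For the outer ladder, $sF_A$ equals $2h_A$ on the left blocks $P_i,P_i'$, and $h_A$ on the right block $R_i$. By (4),
$$sF_A=\varphi+\sigma\cdot2t^2V+O(t^3V)\quad\text{for }A\in\{P_i,P_i'\},\qquad sF_{R_i}=\varphi+O(t^3V).$$
The outer ladder has margin $2t^2V$, so this contradicts Lemma 8.

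*Case 3: $|x_{\mu_i}|<2\rho$ and $|x_{\pi_i}|<2\rho$.* Here $|x_{R_i}|=|2x_{\mu_i}-x_{\pi_i}|<6\rho$, so $R_i$ is neither white nor black. Corollary 3 gives $|h_{R_i}|<6\gamma V$, and the first line of (4) yields
$$\varphi+E=O(t^8V).$$

Moreover, $|x_{\nu_i}|\le2\rho+t^3\le2t^3$. The induction hypothesis thus applies to module $i-1$, and gives $z=\sigma+O(\varepsilon)$ for some sign $\sigma$. The other two lines of (4) become
$$h_{P_i}=\psi+\sigma t^6V+O(t^8V),\qquad h_{P_i'}=\psi+O(t^8V).$$
The inner ladder has force $\psi$ and margin $t^6V$, and it satisfies $sF_A=h_A$ on level 0. This again contradicts Lemma 8.

Hence only Case 1 can occur. ∎

### 6.3 From white blocks to unanimity

*Proof of Theorem 4.* Lemma 9 applies to $i=L$, since $x_{\nu_{L+1}}=0$. We may assume that the core blocks of module $L$ are white. We show in three steps that every node is white.

*All blocks are white.* Suppose that the core of module $i+1$ is white, so that $x_{\nu_{i+1}}\ge1-\varepsilon$. If $i\ge1$, then by (4), each core block of module $i$ has pull at least $V_i/4-O(tV_i)$ and is white. If $i=0$, then the colors around a typical node of $B$ sum to at least
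$$\tfrac34\Delta(1-\varepsilon-\gamma/2)-\Delta/4-k>0,$$
so $B$ is white. By downward induction, all cores are white.

In any ladder, if level $j-1$ is white and $j\le J$, then by (2) the scaled pulls on level $j$ are at least $(1-\varepsilon)/\rho-1$. So levels $1,\dots,J$ are white. By (3), the blocks $X$ and $Y$ are white as well.

*All seed nodes are white.* In a stable coloring, a black node has at least $d/2$ black neighbors. A node of a ladder seed has at most $k+2\varepsilon\Delta/\rho$ black neighbors, and a node of the base seed has at most $\Delta/4+k+\varepsilon\Delta$. Both numbers are less than $d/2$.

*No black nodes remain.* Let $\beta\le\varepsilon/2$ be the largest fraction of black nodes in any block, and let $A$ be a block that attains it. Let $f$ be the indicator function of the black nodes. Then $f$ has mean and variance at most $\beta$ on every block.

A black node $v\in A$ has at most $k$ black neighbors that are not template neighbors. For $A=B$ it has none, since the base seed is white. So $v$ has at least $d/2-k\ge\Delta/3$ black template neighbors, and $\bar f(v)\ge\frac13$. Lemma 2 now gives
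$$\beta\,\big(\tfrac13-\beta\big)^2\le\lambda^2\beta,$$
which forces $\beta=0$.

Only the spare nodes are left. There are at most two of them, so each has at most one black neighbor and must be white.

Thus every stable coloring of $G_L$ is monochromatic. The number of nodes of $G_L$ tends to infinity with $L$, which proves the theorem. ∎

## 7 Conclusion

We have shown that bounded degree and large size do not guarantee that disagreement can persist in a majority process. The internal partition conjecture fails for every sufficiently large degree.

Our value of $d_0$ is very large, and we have not tried to optimize it. The argument says nothing about small degrees. In particular, the case $d=5$ remains open, as does the smallest degree for which the conjecture fails.

Our graphs are also highly inhomogeneous, and the proof depends on cliques that contain a small fraction of the nodes. It would be interesting to know whether the conjecture holds for vertex-transitive graphs. Finally, the conjecture would have made the existence of an internal partition trivial to decide on regular graphs of any fixed degree. The complexity of this decision problem is now a natural question.

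## Appendix A: More details on realizing the template

We show that the template has a realization for every $L$, once $\Delta$ is a sufficiently large multiple of a constant that depends only on $t$.

**Integrality.** The numbers $V_i$ and $c_j$ are all of the form $\frac9{16}t^m$ with $m$ an integer, and all those that we use are at least $\rho/2$. Hence the weights and volumes have a common denominator that depends only on $t$.

The construction repeats itself at every scale, so the nonzero ratios $\omega(A,A')/\operatorname{vol}(A)$ belong to a finite set of rationals that depends only on $t$. We can therefore choose $\Delta$ so that all block sizes are integers, and so that for every pair with $\omega(A,A')>0$, the degrees
$$p=\Delta\,\frac{\omega(A,A')}{\operatorname{vol}(A)},\qquad q=\Delta\,\frac{\omega(A,A')}{\operatorname{vol}(A')}$$
are integers. Here $p$ is the degree on the side of $A$, and $q$ is the degree on the side of $A'$. Both are at least $c\Delta$, for a constant $c>0$ that depends only on $t$.

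**Enough room for the edges.** For such a pair, let
$$r=\frac{|A|}{q}=\frac{|A'|}{p}=\frac{\operatorname{vol}(A)\operatorname{vol}(A')}{\omega(A,A')}.$$
By the previous paragraph, the denominator of $r$ is bounded in terms of $t$.

We claim that $r\ge1$. Since $\omega(A,A')$ is at most the volume of either block, this holds whenever one of the two blocks has volume at least 1. Core blocks of modules $i\ge1$ have this property, and so do the blocks on levels $1,\dots,J-1$ of a ladder. The only remaining pairs are $(Q_J,X)$ and $(Q_J',X)$, for which $r=2\operatorname{vol}(Q_J)\ge1$.

**The bipartite graphs.** Write $r=r_1/r_2$ in lowest terms, so that $r_2\le r_1$. Since $rp$ and $rq$ are integers, $r_2$ divides both $p$ and $q$. Let $p'=p/r_2$ and $q'=q/r_2$.

Take an $r_1$-fold cover $H$ of $K_{q',p'}$ from the theorem in Section 3.3. Its sides have $r_1q'=|A|$ and $r_1p'=|A'|$ nodes, and we identify them with $A$ and $A'$.

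The inherited eigenvalues of $H$ are $\pm\sqrt{p'q'}$ and $0$. So the second singular value of its biadjacency matrix is at most $\sqrt{p'}+\sqrt{q'}$. By the usual spectral argument (see [6]), averaging over neighbors in $H$ is an operator of norm at most
$$1/\sqrt{p'}+1/\sqrt{q'}$$
on functions of mean zero. This holds in both directions, with respect to the uniform distributions on the two sides.

Label each fiber in $A'$ by $\mathbb Z_{r_1}$. For $0\le a<r_2$, let $H_a$ be obtained from $H$ by shifting the labels of all endpoints in $A'$ by $a$. Any fiber in $A$ and any fiber in $A'$ are connected in $H$ by a perfect matching, so the graphs $H_a$ are edge-disjoint. Their union is a simple biregular graph with degrees $p$ and $q$.

The averaging operator of this union is the mean of the operators of the $H_a$, so it satisfies the same norm bound. Since $r_2$ is bounded and $p,q\ge c\Delta$, the bound is at most $\lambda$ for large $\Delta$. This proves (1).

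## Appendix B: More details on the completion

Consider the graph just before the last edges are added in Section 5.3. It has maximum degree $d$ and an even number of nodes. Call a node *open* if its degree in this graph is less than $d$. All core nodes of module $L$ are open, so for large $L$ there are more than $2(d^2+1)$ open nodes.

Add a largest possible set of new edges such that the graph remains simple and has maximum degree $d$. Suppose that the result is not regular. The total missing degree is even, so there are nodes $u$ and $v$ that both miss an edge, where $u=v$ is allowed if this node misses at least two.

At most $2(d^2+1)$ nodes are within distance 2 of $u$ or $v$. Choose an open node $a$ outside this set. It now has degree $d$, since otherwise we could add the edge $ua$. Hence $a$ lies on some new edge $ab$, and $b$ is neither equal nor adjacent to $u$ or $v$.

Replacing $ab$ by the two edges $ua$ and $vb$ gives a larger admissible set of new edges, a contradiction. The completed graph is therefore $d$-regular.
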